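\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{conjecture}[theorem]{\indent\sc Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HD}{H_{\mathcal{D}}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
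\newcommand{\Av}{\mathrm{E}}
\newcommand{\et}{\text{\it \'{e}t}}

\title{\uppercase{Ranks of motivic cohomology and Beilinson's regulator in negative weights}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beshenov (2020) constructed Weil-\'{e}tale cohomology of arithmetic schemes in negative weights. To compare it with zeta values, one has to assume Beilinson's conjecture that the real regulator is bijective. We prove that in weights greater than the dimension this conjecture, taken for all projective varieties over $\QQ$, is equivalent to the upper bounds on ranks that it predicts. Thus the existence of enough motivic classes and the non-vanishing of the regulator determinant both follow from inequalities in which no regulator appears. The main step is unconditional. It is an analogue of Dirichlet's unit theorem for Milnor symbols on varieties of any dimension.
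\end{abstract}

\section{Introduction}

Lichtenbaum's Weil-\'{e}tale program \cite{Li} asks for a description of the leading Taylor coefficients of $\zeta(X,s)$ as Euler characteristics. Flach and Morin \cite{FM} gave it a precise form for proper regular schemes over $\ZZ$. For $n<0$, Beshenov \cite{Be1} attached a perfect complex $R\Gamma_{W,c}(X,\ZZ(n))$ to every arithmetic scheme whose groups $H^i(X_\et,\ZZ^c(n))$ are finitely generated; this is his Conjecture $\mathbf{L}^c(X_\et,n)$. The special value formula of \cite{Be2} needs a second assumption $\mathbf{B}(X,n)$, which is Beilinson's conjecture \cite{Bei} that the real regulator is an isomorphism.

For number rings this is Borel's theorem \cite{Bo,Bu}. In higher dimension it raises two problems: to bound motivic cohomology from above, and to produce classes whose regulators span Deligne cohomology. The second has been approached through special geometry, for instance for CM elliptic curves \cite{Bl,Den}, modular curves \cite{Bei}, and curves with many torsion points \cite{DJZ,LJ,BLN}; see \cite{ABH} for a recent account. A general construction has to use arithmetic, since the real regulator vanishes on $K_2$ of a very general complex curve of genus at least two \cite{Co}.

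We show here that in negative weights a solution of the first problem gives a solution of the second, for all varieties at once. We do not prove the upper bounds themselves, and we say nothing about $L$-values.

\subsection*{Notation and conventions}

\paragraph{Motivic cohomology.}
A \textbf{variety} is a reduced separated scheme of finite type over $\QQ$. We use Voevodsky's motives with rational coefficients and put
\[ H^i(X,m)=\Hom(M(X),\QQ(m)[i])\otimes\RR . \]
The groups $H^i(X,Y;m)$ of a pair are defined in the same way.

\paragraph{The regulator.}
We always have $m>\dim X$, so real Deligne cohomology is
\[ \HD^i(X,m)=H^{i-1}(X(\CC),\RR(m-1))^{G_\RR},\qquad G_\RR=\operatorname{Gal}(\CC/\RR). \]
Beilinson's regulator $\reg\colon H^i(X,m)\to\HD^i(X,m)$ comes from a morphism of motivic ring spectra \cite{HS}. It is therefore compatible with products, Gysin maps and the usual exact sequences.

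\paragraph{Flags.}
Let $K/\QQ$ be finitely generated of transcendence degree $m-1$. A \textbf{flag} of $K$ is a surjective valuation $v\colon K^\times\to\ZZ^m$, for the lexicographic order. By Abhyankar's inequality it lies over a prime number. It defines an iterated residue
\[ \partial_v\colon K^M_m(K)\to\ZZ,\qquad \{a_1,\dots,a_m\}\mapsto\det(v(a_1),\dots,v(a_m)). \]
If $i=m=\dim X+1$, we let $H^i(X,m)_0$ be the subspace killed by all flags of the components of dimension $m-1$. In all other cases $H^i(X,m)_0=H^i(X,m)$. We write $H^i(X,Y;m)_0$ for the preimage of $H^i(X,m)_0$. For a number field, $H^1(K,1)_0=\mathcal{O}_K^\times\otimes\RR$. Remark~\ref{rmk:integral} compares these subspaces with the usual integral classes.

\paragraph{General position.}
Let $\mathcal{N}$ be $\mathbb{P}^1$ with $0$ and $\infty$ identified. Then $M(\mathcal{N})=\QQ\oplus\QQ[1]\oplus\QQ(1)[2]$. For $X$ smooth projective and $Z=X\times\mathcal{N}^j$, it follows that $H^i(X,m)$ is a direct summand of $H^{i+j}(Z,m)$, and likewise for $\HD$. We stratify $Z$ according to which coordinates are at the node. Hypersurfaces of $Z$ are \textbf{in general position} if at each point the equations of those passing through it have independent differentials along the stratum.

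\subsection*{Assumptions}

Let $m\ge2$. Call $(X,i)$ \textbf{admissible} in weight $m$ if $X$ is projective and either $\dim X\le m-2$, or $\dim X=m-1$ and $i\le m$. In the numbering of \cite{Be1}, the first case is $n<0$ and the second is $n=0$.

\begin{conjecture}
$\mathbf{B}(m)$: the map $\reg\colon H^i(X,m)_0\to\HD^i(X,m)$ is bijective for all admissible $(X,i)$.
\end{conjecture}

\begin{conjecture}
$\mathbf{U}(m)$: if $(X,i)$ is admissible, $X$ is smooth and connected, and $Y$ is empty or a smooth hyperplane section, then
\[ \dim H^i(X,Y;m)_0\le\dim\HD^i(X,Y;m). \]
\end{conjecture}

The right-hand side is a topological invariant of the complex points with their involution.

\subsection*{Main results}

\begin{maintheorem}\label{thm:I}
Let $m\ge2$. Conjectures $\mathbf{B}(2),\dots,\mathbf{B}(m)$ all hold if and only if Conjectures $\mathbf{U}(2),\dots,\mathbf{U}(m)$ all hold.
\end{maintheorem}

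Together with finite generation over finite fields, the bounds $\mathbf{U}(m)$ thus make the regulator of every arithmetic scheme a quasi-isomorphism for all $n<0$ (Corollary~\ref{cor:arith}). The classes are supplied by the following result, which assumes no conjecture.

\begin{maintheorem}\label{thm:II}
Let $X$ be a smooth projective geometrically connected variety of dimension $a\ge1$. Let $m>a$ and $Z=X\times\mathcal{N}^{m-1-a}$. There are a projective embedding of $Z$ and a dense open $X^\circ\subset X$ with the following property.

Let $\gamma\in\HD^{a+1}(X,m)\subset\HD^m(Z,m)$ come from the cohomology with compact support of $X^\circ(\CC)$. Then there are hypersurfaces over $\QQ$ in general position, with complement $U\subset Z$, and a real linear combination $\xi$ of cup products of $m$ units on $U$, such that
\[ \reg\xi=\gamma|_U\qquad\text{and}\qquad\partial_v\xi=0\ \text{ for every flag }v\text{ of }\QQ(Z). \]
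\end{maintheorem}

For $m=a+1$, it follows that at the generic point of $X$ every class in $\HD^m(X,m)$ is the regulator of an element of $K_m^M(\QQ(X))\otimes\RR$ killed by all flags (see the proof of Lemma~\ref{lem:middle}). For number fields the corresponding statement is Dirichlet's theorem, where the product formula imposes one condition.

\subsection*{Outline of the paper}

In \S\ref{sec:I} we deduce Theorem~\ref{thm:I} from Theorem~\ref{thm:II}, and \S\ref{sec:cons} contains the application to arithmetic schemes. The factor $\mathcal{N}$ raises the weight, as in Bloch's approach to $K_3$ through a relative $K_2$ \cite{Bl}.

The rest of the paper proves Theorem~\ref{thm:II}. In \S\ref{sec:grid} a monodromy argument gives symbols with regulator $\gamma$, with no control at finite primes. In \S\ref{sec:random} we choose a large arrangement in which many resultants have only small prime factors, so that each prime is shared by many symbols. If Theorem~\ref{thm:II} failed, then $\gamma$ would be detected by a linear relation between the regulator and the flag symbols. In \S\ref{sec:II} we exclude this by a variance estimate and an induction over the faces of the arrangement. These two steps are modelled on Garland's method \cite{Gar} and on the local-to-global arguments of \cite{KKL}.

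Two appendices contain the analytic number theory. Appendix~\ref{app:hecke} adapts the large sieve of Lemke Oliver and Smith \cite{LS} to Hecke characters of infinite order. Appendix~\ref{app:count} counts the resultants; small primes are removed by a congruence, as in \cite{GT}.

\section{Proof of Theorem I}\label{sec:I}

In this section we take Theorem~\ref{thm:II} for granted. In both lemmas we assume $\mathbf{B}(b)$ for $2\le b<m$.

\begin{lemma}\label{lem:extend}
Take hypersurfaces in general position on $Z$. Let $Y$ be an intersection of some of them (possibly $Y=Z$), let $b=\dim Y$, and let $V\subset Y$ be the complement of some of the others. Suppose that $\xi\in H^{b+1}(V,b+1)_0$ and $\gamma\in\HD^{b+1}(Y,b+1)$ satisfy $\reg\xi=\gamma|_V$. Then $\xi$ extends to a class in $H^{b+1}(Y,b+1)_0$ with regulator $\gamma$.

\begin{proof}
We use induction on $b$ and on the number of hypersurfaces removed. If $V\ne Y$, put one of them back and write $V=V'\setminus D$. The pair $(V',D)$ is \'{e}tale locally $(D\times\mathbb{A}^1,D)$, so there is a Gysin sequence
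\[ H^{b-1}(D,b)\to H^{b+1}(V',b+1)\to H^{b+1}(V,b+1)\to H^b(D,b). \]
The residue of $\xi$ has regulator zero. It lies in $H^b(D,b)_0$, because a flag of $D$ composed with $\operatorname{ord}_D$ is a flag of $V$. By induction it extends to the closure of $D$ with regulator zero. It then vanishes by $\mathbf{B}(b)$, or by Dirichlet's theorem if $b=1$. Hence $\xi$ extends to a class $\xi'$ on $V'$, and $\reg\xi'-\gamma$ is the Gysin image of some $\eta\in\HD^{b-1}(D,b)$.

If $b=1$ then $\eta=0$. If $b\ge2$ and $V'=Y$, then $D$ is projective, $\eta$ is a regulator by $\mathbf{B}(b)$, and we correct $\xi'$.

Suppose finally that $V'\ne Y$, with inclusion $j$. As $V'$ is a local complete intersection, $Rj_*\RR[b]$ is perverse. Artin vanishing on $Y\setminus\overline D$ and transversality show that $H^{b-2}(V'(\CC))\to H^{b-2}(D(\CC))$ is surjective. The class of $D$ on $V'$ is zero, since a power of $\mathcal{O}(1)$ is trivial there. By the projection formula the Gysin image of $\eta$ is zero, and we continue with $\xi'$.
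\end{proof}
\end{lemma}

\begin{lemma}\label{lem:middle}
If $X$ is smooth, projective and connected of dimension $a$, with $1\le a<m$, then $\reg\colon H^{a+1}(X,m)_0\to\HD^{a+1}(X,m)$ is surjective.

\begin{proof}
Let $K$ be the field of constants of $X$. Choose a smooth complete intersection $X'$ of dimension $a$ in the Weil restriction of $X$ from $K$ to $\QQ$. Pull-back along $X'_K\to X'$ and push-forward along $X'_K\to X$ preserve the vanishing of flags, because residues are compatible with norms. On cohomology their composition is Poincar\'{e} dual to
\[ H_a(X'(\CC))\to H_a\Bigl(\prod_{\sigma\colon K\to\CC}X^\sigma(\CC)\Bigr)\to\bigoplus_\sigma H_a(X^\sigma(\CC)), \]
which is surjective by the Lefschetz theorem. So we may assume that $X$ is geometrically connected.

Shrink $X^\circ$ so that its complement is a divisor containing a hyperplane section, and let $D$ be a resolution of this divisor. The kernel $\mathcal{K}$ of $H^a(X(\CC))\to H^a(X^\circ(\CC))$ is the Gysin image of $H^{a-2}(D(\CC))$ \cite[8.2.8]{De}. Its orthogonal $\mathcal{K}^\perp$ is the image of $H^a_c(X^\circ(\CC))$. This is a Hodge substructure of primitive cohomology, so the pairing is nondegenerate on it, and $H^a(X(\CC))=\mathcal{K}\oplus\mathcal{K}^\perp$.

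If $a=1$ then $\mathcal{K}=0$. Otherwise $\mathbf{B}(m-1)$ for $D$ shows that the invariant classes in $\mathcal{K}$ are regulators of classes vanishing at the generic point. To an invariant class in $\mathcal{K}^\perp$ we apply Theorem~\ref{thm:II} and Lemma~\ref{lem:extend}, and then project from $H^m(Z,m)$ to $H^{a+1}(X,m)$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:I}]
The five lemma shows that $\mathbf{B}(m)$ implies $\mathbf{U}(m)$. For the converse we use induction on $m$, and then on $a=\dim X$. The case $a=0$ is Borel's theorem.

Let $X$ be smooth and connected, with a smooth hyperplane section $Y$. By $\mathbf{U}(m)$ it is enough to prove surjectivity. For $i=a+1$ this is Lemma~\ref{lem:middle}. For $i>a+1$ we have $a\le m-2$, the Gysin map $\HD^{i-2}(Y,m-1)\to\HD^i(X,m)$ is surjective, and we apply $\mathbf{B}(m-1)$.

For $i\le a$, we claim that $\reg$ is injective on $H^{i+1}(X,Y;m)_0$. If $i<a$, this group is zero by $\mathbf{U}(m)$ and the Lefschetz theorem. If $i=a$, consider
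\[ H^a(Y,m)\to H^{a+1}(X,Y;m)_0\to H^{a+1}(X,m)_0\to H^{a+1}(Y,m). \]
The regulator is bijective on the outer terms and surjective on the third. So it is surjective on the second, and then injective by $\mathbf{U}(m)$. Now let $\gamma\in\HD^i(X,m)$. By induction $\gamma|_Y$ is the regulator of a class on $Y$. By the claim this class has boundary zero, so it extends to $X$. The extension has regulator $\gamma$, since $\HD^i(X,m)\to\HD^i(Y,m)$ is injective.

If $X$ is singular, take a resolution with centre and exceptional locus of smaller dimension, and apply the five lemma to the blow-up sequence. The condition on flags only involves the resolution.
\end{proof}

\section{Consequences for arithmetic schemes}\label{sec:cons}

\begin{corollary}\label{cor:arith}
Assume $\mathbf{U}(m)$ for all $m\ge2$, and assume $\mathbf{L}^c$ for schemes over finite fields. Then for every separated scheme $X$ of finite type over $\ZZ$ and every $n<0$, the regulator
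\[ R\Gamma(X_\et,\RR^c(n))\to R\Gamma_{BM}(G_\RR,X(\CC),\RR(n))[1] \]
is a quasi-isomorphism.

\begin{proof}
Over finite fields the groups $H^i(-,\ZZ^c(n))$ are finite by \cite[Proposition~4.2]{Be1}. By localization, the left-hand side therefore depends only on the motive with compact support of $X_\QQ$, and we define the map by applying $\reg$ to that motive. The latter lies in the triangulated category generated by motives of smooth projective varieties $X'$. For these the map is the regulator in weight $\dim X'+1-n\ge\dim X'+2$, and Theorem~\ref{thm:I} applies.
\end{proof}
\end{corollary}

This is the assertion $\mathbf{B}(X,n)$ of \cite[\S2]{Be2}, stated there for $X_\CC$ smooth and quasi-projective. It is what trivializes $\det R\Gamma_{W,c}(X,\ZZ(n))\otimes\RR$.

\begin{remark}\label{rmk:integral}
For smooth projective $X$, the integral classes of \cite{Sch} lie in $H^i(X,m)_0$. For $H^2(X,2)$ of a curve the two subspaces agree, since a function with trivial divisor on a curve over a finite field is a root of unity. In the other admissible cases their equality is predicted by Parshin's conjecture for the special fibres. This comparison is not used in the proofs of our theorems.
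\end{remark}

\begin{remark}
Lemma~\ref{lem:middle} has no hypothesis when $m=2$. When $m=3$, its proof needs only Borel's theorem and injectivity on $H^2(Y,2)_0$ for projective curves $Y$; the blow-up sequence reduces this to smooth $Y$. So suppose that integral $K_2$ has rank at most $g[K:\QQ]$ for every curve of genus $g$ over a number field $K$. Then the regulator is surjective on $K_4^{(3)}\otimes\RR$ of every such curve, and on $K_3^{(3)}\otimes\RR$ of every smooth projective surface over a number field.
\end{remark}

\section{Grids and vanishing simplices}\label{sec:grid}

We now fix $X$ and $Z$ as in Theorem~\ref{thm:II}, and put $d=\dim Z=m-1$. Embed $Z$ by an exterior product of very ample line bundles, with degree $N\ge5$. Ratios of sections give \'{e}tale maps from dense opens $X^\circ\subset X$ and $\mathcal{N}^\circ\subset\mathcal{N}$ to affine spaces. Their product is an \'{e}tale map
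\[ \pi=(L_1/L_0,\dots,L_d/L_0)\colon Z^\circ\to\mathbb{A}^d, \]
where the $L_i$ are linear forms and $L_0$ has no zero on $Z^\circ$. The generator of $H^1(\mathcal{N}(\CC))$ is intersection with a circle in $\mathcal{N}^\circ(\CC)$. Hence our class $\gamma$ is a linear combination of classes of compact $d$-cycles in $Z^\circ(\CC)$.

Let $\Lambda_i$ be the lattice of integral forms in the homogeneous coordinates, of degree $1$ for $i\le d$ and of degree $e=4N$ for $i=m$. Let $R(f_1,\dots,f_m)$ be the \textbf{resultant}: the primitive, absolutely irreducible polynomial that vanishes when the forms have a common zero on $Z$. It has degree $N$ in $f_m$ and degree $eN$ in each other form. If the forms other than $f_i$ cut out a reduced finite scheme $x$, then
\begin{equation}\label{eq:poisson}
R(f)=\text{const}\cdot\prod_{z\in x(\CC)}f_i(z),
\end{equation}
with a nonzero constant independent of $f_i$.

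\begin{definition}
A \textbf{grid} of size $r\ge2$ is a family of forms $g_{i,a}\in\Lambda_i\otimes\CC$ in general position, where $1\le i\le m$ and $1\le a\le r$. We denote its complement by $U_g$. A \textbf{cell} is an element $c\in\{1,\dots,r\}^m$, and $g_c=(g_{1,c_1},\dots,g_{m,c_m})$. A function on a product of $m$ finite sets is \textbf{balanced} if its sum over any one variable is zero. Let $E$ be the space of balanced real functions on cells. For $\nu\in E$ put
\[ \xi_g(\nu)=\sum_c\nu(c)\,\{g_{1,c_1}/g_{1,1},\dots,g_{m,c_m}/g_{m,1}\}. \]
\end{definition}

Since $\nu$ is balanced, the choice of denominators does not matter. The goal of this section is the following statement.

\begin{proposition}\label{prop:grid}
There are a real grid $g^0$, a nonempty set of cells $S$, and functions $\nu_g^*,\nu_g^c\in E$ $(c\in S)$, supported on $S$ and depending continuously on a real grid $g$ near $g^0$, such that
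\[ \reg\xi_g(\nu^*_g)=\gamma|_{U_g},\qquad\reg\xi_g(\nu^c_g)=0,\qquad\nu^c_g(c)=1. \]
\end{proposition}

The groups $H^d(U_g(\CC),\CC)$ form a local system on the connected space $\mathcal{G}$ of complex grids. Let $\mathbb{H}$ be its fibre at a real base point. For rational $\nu$, the Deligne class of $\xi_g(\nu)$ lies in $H^d(U_g(\CC),\CC/\QQ(m))$ and varies holomorphically. We lift these classes to a holomorphic map $\Phi\colon\widetilde{\mathcal{G}}\to\Hom(E,\mathbb{H})$ on the universal cover.

At a general point of the divisor $R(g_c)=0$, the hypersurfaces of $g_c$ meet at one smooth point of $Z$, and general position holds elsewhere. Along a transversal disc with parameter $t$, their local model in a ball $\mathbb{B}$ is
\[ t_1=0,\quad\dots,\quad t_d=0,\qquad t_1+\dots+t_d=t. \]
They bound a simplex, which defines a class $\Delta\in H^d(U_g(\CC),\QQ)$ by intersection. The classes obtained from $\Delta$ by transport along paths in $\mathcal{G}$ are the \textbf{vanishing simplices} of $c$.

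\begin{lemma}\label{lem:monodromy}
For each vanishing simplex $\Delta\in\mathbb{H}$ of $c$, some deck transformation changes $\Phi$ by the constant map $\nu\mapsto\pm(2\pi i)^m\nu(c)\Delta$.

\begin{proof}
It suffices to treat the loop around $t=0$. Let $V$ be the complement of the hypersurfaces not in $g_c$. It is affine, and for $t\ne0$ it is covered by the $m$ affine opens $g_{i,c_i}\ne0$, whose intersection is $U_g$. In the \v{C}ech spectral sequence, Artin vanishing gives $E_2^{m-1,d}=H^{m-1+d}(V(\CC))=0$. So $H^d(U_g(\CC))$ is spanned by classes that extend across one of the hypersurfaces of $g_c$. After that hypersurface is omitted, nothing degenerates at $t=0$. Hence the loop acts trivially on the local system.

Outside $\mathbb{B}$ the family is topologically trivial over the whole disc, and the entries of the symbols remain units. So the variation of $\Phi(\nu)$ restricts to zero there. It therefore comes from the $d$-th homology of $\mathbb{B}$ relative to the $m$ hypersurfaces, which is spanned by $\Delta$.

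A small torus around $t_1=\dots=t_d=0$ meets $\Delta$ once. The period of $\Phi(\nu)$ on it is $\pm(2\pi i)^d$ times the logarithm of the iterated tame symbol. That logarithm is $\nu(c)\log t$ plus a holomorphic function, which gives the coefficient.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:cubes}
There is an $r_0$ such that on every grid of size $r_0$, the class $\gamma|_{U_g}$ is a linear combination of vanishing simplices.

\begin{proof}
The assertion is invariant under transport, so one grid suffices. Cut each factor of $\CC^d$ into small squares. Since $\pi$ is a local homeomorphism, a compact cycle in $Z^\circ(\CC)$ is homologous to a sum of lifts of $d$-dimensional faces of the product decomposition. For $i\le d$, take as the $i$-th row the forms $L_i-wL_0$, where $w$ runs over the finitely many vertices that occur.

A face with a vertex among its factors lies in one of these hypersurfaces. Any other face is a product of $d$ edges, hence is $[0,1]^d$ in coordinates $t_i$ that are affine functions of $L_i/L_0$. For each such face choose a general $\lambda\in(d,d+1)$, and put $L_0^e(\sum t_i-\lambda)$ in the last row. The cube is the alternating sum, over $w\in\{0,1\}^d$, of the simplices
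\[ \{t\in\RR^d: t_i\ge w_i,\ \textstyle\sum t_i\le\lambda\}. \]
If the squares are small, these simplices lift together with the cube. Each shrinks to a point as $\lambda$ decreases.

Our hypersurfaces cross normally in $Z^\circ$. So the relation persists, by an isotopy near its compact support, when we move the forms slightly into general position and fill up the rows with general forms. The shrinking paths can be perturbed in the same way. The simplices thus become vanishing simplices.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:grid}]
Let $F_\infty$ be the $\CC$-linear involution of $\mathbb{H}$ induced by conjugation of points, and put $\Pi=(1+(-1)^dF_\infty)/2$. For real $g$ near the base point, $F_\infty\overline{\Phi}-\Phi$ is constant. Hence $\nu\mapsto\reg\xi_g(\nu)$ is the restriction to real $g$ of a holomorphic map $\Psi=\Pi\Phi+\text{const}$ on $\widetilde{\mathcal{G}}$.

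For a set of cells $S'$, let $E_{S'}\subset E$ consist of the functions supported on $S'$. Choose a real $g^0$ near the base point at which the complexification of each $\Psi|_{E_{S'}}$ has its maximal rank over $\widetilde{\mathcal{G}}$. Let $S$ be the union of the supports of the elements of $\ker\Psi(g^0)$. Constancy of rank gives the functions $\nu_g^c$.

The Gysin sequences give $\dim\mathbb{H}=O(r^d)$. Therefore
\[ |S|\ge\dim\ker\Psi(g^0)\ge(r-1)^m-O(r^{m-1}). \]
For large $r$, a random subgrid of size $r_0$ thus has all its cells in $S$ with positive probability.

Let $\Delta$ be a vanishing simplex of $c\in S$, and let $g$ be near $g^0$. By Lemma~\ref{lem:monodromy}, the map
\[ \nu\mapsto\Psi(g)(\nu)\pm(2\pi i)^m\nu(c)\Pi\Delta \]
is another value of $\Psi$. Its image on $E_S\otimes\CC$ contains $\Pi\Delta$, as we see from $\nu_g^c$, and so it contains the image of $\Psi(g)$ too. By maximality of rank, $\Pi\Delta\in\Psi(g)(E_S\otimes\CC)$. Lemma~\ref{lem:cubes} now gives $\gamma=\Pi\gamma\in\Psi(g)(E_S)$, and constancy of rank gives $\nu_g^*$.
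\end{proof}

\section{A random arrangement}\label{sec:random}

We replace each form of $g^0$ by a large set of integral forms.

\paragraph{Parameters.}
The scheme of common zeros of universal forms $f_1,\dots,f_m$ is a vector bundle over $Z$, hence reduced. So on each standard affine chart of $Z$, the resultant lies in the ideal $(f_1,\dots,f_m)$. Let $A$ be a common denominator for these identities.

Fix $f^0\in\prod\Lambda_i$ with $R_0=R(f^0)\ne0$. For a large integer $P$, put $W=|AR_0|\cdot P!$ and $R^*=|R/R_0|$. If $f\equiv f^0\pmod W$, then $R^*(f)$ is an integer prime to $W$.

Next fix a small $\eta>0$, and then a large integer $k$. For $B\to\infty$ put
\[ y=B^\eta,\qquad u=3k/2,\qquad B_1=\dots=B_d=B,\qquad B^{deN}B_m^N=y^u. \]
We let $P\to\infty$ sufficiently slowly. The notation $o(1)$ refers to this limit and is uniform in test functions with a given bound.

Let $\mathcal{P}$ be the set of primes in $[y,y^2]$. Put $s=s(p)=\log p/\log y$ and $\mu(p)=s(p)/p$. The image of $\mu$ under $s$ tends to Lebesgue measure on $[1,2]$. Let $\phi_h$ be the $h$-fold convolution of the indicator function of $[1,2]$.

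\begin{definition}
A \textbf{mark} is a pair $\zeta=(p,\tau)$, with $p\in\mathcal{P}$ and $\tau\in\prod\Lambda_i/p^2$, such that $p$ exactly divides $R(\tau)$, and $R$ stays a nonzero polynomial modulo $p$ when any $m-1$ entries of $\tau$ are substituted. It is a mark of $f$ if $f\equiv\tau\pmod{p^2}$. We put $\iota_p(f)=p$ if $f$ has a mark at $p$, and $\iota_p(f)=0$ otherwise.
\end{definition}

By the Lang--Weil estimate, $\iota_p$ has mean $1+o(1)$ over all residues. Its mean over any one form, the others being fixed, is at most $\deg R$.

Suppose we are given finite sets $G_{i,a}\subset\Lambda_i$. We define a probability $\bP$ on \textbf{marked tuples} $(f,\zeta)$ as follows. Choose $c\in S$ uniformly, $p$ proportionally to $\mu$, and a mark $(p,\tau)$ uniformly. Then choose the $f_i\in G_{i,c_i}$ independently and uniformly in the classes $\tau_i$. Two marks with distinct primes give a probability $\bP_2$ in the same way. We write $\bP[\cdot]$ for integrals.

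A \textbf{part} of $(f,\zeta)$ is either $f_I=(f_i)_{i\in I}$ or $(f_I,\zeta)$, where $I$ is a \emph{proper} subset of $\{1,\dots,m\}$. Its \textbf{shape} records $I$ and whether the mark is present. Given a part, the cell is uniform among those compatible with it.

\begin{proposition}\label{prop:count}
One can choose the sets $G_{i,a}$ with the following properties.
\begin{enumerate}
\item[$1)$] All the forms together are in general position. Each $f\in G_{i,a}$ satisfies $f\equiv f_i^0\pmod W$ and $f/B_i=g^0_{i,a}+o(1)$.
\item[$2)$] If $q$ is a product of at most three primes of $\mathcal{P}$, then $G_{i,a}$ is equidistributed modulo $q^2$, with relative error $o(1)$ in each class.
\item[$3)$] For $h=k$ and $h=k+1$ there is a nonnegative measure $\bQ_h$, symmetric in the marks, on the tuples $f$ with marks $\zeta_1,\dots,\zeta_h$ such that
\[ R^*(f)=p_1\cdots p_h. \]
It has the following marginals. Let $\psi$ be a bounded function of the cell and of a part of $(f,\zeta_1)$. If $\psi'$ is another such function, then
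\[ \bQ_h[\psi\psi']=\bP[\phi_{h-1}(u-s_1)\psi\psi']+o(1). \]
If instead $\psi'$ depends on the cell and on a part of $(f,\zeta_2)$, then
\[ \bQ_h[\psi\psi']=\bP_2[\phi_{h-2}(u-s_1-s_2)\psi\psi']+o(1). \]
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:count}. For large $k$, the densities in 3) are continuous and positive.

We now fix a cell, condition all measures on it, and write $\Av$ for the uniform average over $\prod G_{i,c_i}$. For a bounded function $\psi(f_I,\zeta)$ put
\[ \overline\psi(f_I)=\sum_p\mu(p)\,\Av[\iota_p\psi\mid f_I]. \]
This is again bounded.

\begin{lemma}\label{lem:indep}
For bounded functions of parts,
\begin{align*}
\bP[\psi(f_I,\zeta)\,\psi'(f_{I'})]&=\Av[\overline\psi\,\psi']+o(1),\\
\bP_2[\psi(f_I,\zeta)\,\psi'(f_{I'},\zeta')]&=\Av[\overline\psi\,\overline{\psi'}]+o(1).
\end{align*}

\begin{proof}
Let $b_p$ be bounded functions of $f_i$ modulo $p^2$. By 2), and since $\max\mu(p)\to0$, the sum $\sum\mu(p)b_p$ has variance $o(1)$. The same holds when $f_i$ is confined to a class modulo $p'^2$.

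For the first formula, let $i\in I'\setminus I$ and choose $j\notin I'$. The average of $\iota_p\psi$ over $f_j$ is bounded and depends on $f_i$ only modulo $p^2$. So we may replace $\psi'$ by its average over $f_i$, which does not change the right-hand side. Repeating this, we reach $I'\subset I$, where the formula is the definition of $\overline\psi$.

For the second formula, fix $\zeta'$ and argue in the same way inside the classes modulo $p'^2$. Then exchange the roles of the two marks. We reach $I=I'$. The other forms now enter only through their residues modulo $p^2$ and $p'^2$, which are independent by 2).
\end{proof}
\end{lemma}

Taking $I=\emptyset$ in the first formula, we see that $f_{I'}$ is uniformly distributed up to $o(1)$, even if $s$ is confined to a fixed interval.

For two parts $\alpha,\beta$ of a tuple, let $\alpha\cap\beta$ consist of their common forms and their common mark, if there is one. In the next two statements the cell is random again.

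\begin{corollary}\label{cor:rare}
Let $\alpha,\beta$ be parts of fixed shapes, possibly with different marks. Suppose that $\bP(\beta\in\mathcal{Y}\mid\alpha\cap\beta)\le\epsilon$ for every value of $\alpha\cap\beta$. Then the event $\{\alpha\in\mathcal{X},\ \beta\in\mathcal{Y}\}$ has measure $O(\epsilon)\,\bP(\alpha\in\mathcal{X})+o(1)$, both for $\bP$ (or $\bP_2$) and for $\bQ_h$.

\begin{proof}
By 3) it suffices to treat $\bP$ and $\bP_2$. Conditioning on the cell multiplies $\epsilon$ by at most $|S|$. If the parts share a mark, they are then independent given $\alpha\cap\beta$. Otherwise Lemma~\ref{lem:indep}, applied to the two indicator functions, gives the measure as $\Av[\overline\psi\,\overline{\psi'}]+o(1)$. The mean of $\overline{\psi'}$ given the common forms is $O(\epsilon)$.
\end{proof}
\end{corollary}

\begin{lemma}\label{lem:variance}
There is a constant $C_0$ with the following property. If on each cell $\Psi(f,\zeta)$ is a sum of boundedly many bounded real functions of parts, then
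\[ \bP[\Psi^2]\le C_0\sum_{h=k}^{k+1}\bQ_h\Bigl[\Bigl(\sum_{l=1}^h\Psi(f,\zeta_l)\Bigr)^2\Bigr]+o(1). \]

\begin{proof}
Consider the quadratic form on $L^2[1,2]$ given by
\begin{align*}
\mathcal{Q}(\vartheta)&=\sum_{h=k}^{k+1}\int_{s_1+\dots+s_h=u}\Bigl(\sum_l\vartheta(s_l)\Bigr)^2\\
&=\int\kappa_1(s)\vartheta(s)^2+\iint\kappa_2(s,s')\vartheta(s)\vartheta(s'),
\end{align*}
where $\kappa_1=\sum_h h\,\phi_{h-1}(u-s)$ and $\kappa_2=\sum_h h(h-1)\,\phi_{h-2}(u-s-s')$.

If $\mathcal{Q}(\vartheta)=0$, then $\vartheta(s)+\vartheta(s')$ depends only on $s+s'$, so $\vartheta(s)=a+bs$. Moreover $ha+bu=0$ for both values of $h$, so $\vartheta=0$. Since $\kappa_1$ is bounded below and $\kappa_2$ defines a compact operator, $\mathcal{Q}(\vartheta)\gg\|\vartheta\|^2$.

Fix the cell and divide $[1,2]$ into intervals $J$, with mesh tending to zero slowly. For $s\in J$, let $\Psi_s(f)$ be the sum of $|J|^{-1}\overline{1_J\psi}$ over the terms $\psi$ of $\Psi$. Lemma~\ref{lem:indep} gives
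\[ \bP[1_J\Psi^2]=|J|\,\Av[\Psi_s^2]+\bP[1_J(\Psi-\Psi_s)^2]+o(1). \]
Expand the squares in the statement, and apply 3) and Lemma~\ref{lem:indep}. The sum over $h$ becomes
\[ \bP[\kappa_1(s)(\Psi-\Psi_s)^2]+\Av\bigl[\mathcal{Q}(s\mapsto\Psi_s(f))\bigr]+o(1). \]
These two terms dominate the two contributions to $\bP[\Psi^2]$.
\end{proof}
\end{lemma}

\section{Proof of Theorem II}\label{sec:II}

Let $G_i=\bigcup_aG_{i,a}$, and let $U$ be the complement of all these hypersurfaces. A balanced function $\nu$ on $\prod G_i$ defines $\xi(\nu)\in H^m(U,m)$ as before.

Let $v$ be a flag of $\QQ(Z)$ over $p$. For an integral form $f$ put $v(f)=v(f/x^{\deg f})\ge0$, where $x$ is a homogeneous coordinate of least valuation. For a tuple put $\partial_v(f)=\det(v(f_1),\dots,v(f_m))$. Then
\[ \partial_v\xi(\nu)=\sum_f\nu(f)\,\partial_v(f). \]

\begin{lemma}\label{lem:local}
If $p\nmid AR(f)$, then $\partial_v(f)=0$. If $p^t\nmid AR(f)$, then on the tuples congruent to $f$ modulo $p^t$, the function $\partial_v$ is independent of one of the $m$ forms.

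\begin{proof}
By the choice of $A$, there is an $i$ with $v(f_i)\le v(AR(f))$. In the first case $v(f_i)=0$. In the second, $v(f_i)<v(p^t)$, so $v$ is constant on the class of $f_i$ modulo $p^t$.
\end{proof}
\end{lemma}

Suppose that no $\xi(\nu)$ satisfies the conclusion of Theorem~\ref{thm:II}. By linear algebra there are a functional $\lambda$ on $\HD^m(U,m)$ with $\lambda(\gamma|_U)=1$, and real linear combinations $\theta_p$ of the $\partial_v$ over $p$, almost all zero, such that
\[ \lambda(\reg\xi(\nu))=\sum_f\nu(f)\sum_p\theta_p(f) \]
for all balanced $\nu$. By Lemma~\ref{lem:local} and the congruence modulo $W$, the primes $p\le P$ contribute nothing. For a tuple with a mark $\zeta$ at $p$, define
\[ F(f,\zeta)=\sum_{\ell>P}\theta_\ell(f)-\theta_p(f)\,\frac{\log R^*(f)}{\log p}. \]
Only the primes $\ell$ dividing $R^*(f)$ contribute to the sum. Hence
\begin{equation}\label{eq:global}
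\sum_{l=1}^hs_l\,F(f,\zeta_l)=0\qquad\text{on the support of }\bQ_h.
\end{equation}

Let $\zeta=(p,\tau)$ be a mark. Let $g$ be a grid with $g_{i,a}\in G_{i,a}$ and $g_{i,a}\equiv\tau_i\pmod{p^2}$. Scaling a row does not affect $\xi_g$, so Proposition~\ref{prop:grid} applies to $g$. We claim that
\begin{equation}\label{eq:local}
\sum_{c'}\nu_g^c(c')F(g_{c'},\zeta)=0\quad(c\in S),\qquad\sum_{c'}\nu_g^*(c')F(g_{c'},\zeta)=1.
\end{equation}
The first term of $F$ gives these values, so we must show that the second gives zero. By Lemma~\ref{lem:local}, $\theta_p(g_{c'})$ is a sum of functions each independent of some coordinate $c'_i$. It thus suffices to show that $\sum\nu(c')\log|R(g_{c'})|=0$ when only $c'_i$ varies. By \eqref{eq:poisson} this is a sum, over the common zeros $z$ of the other $d$ forms, of the numbers $\sum\nu(c')\log|g_{i,c'_i}(z)|$. Each is a multiple of the period of $\reg\xi_g(\nu)$ on a small torus around $z$. It vanishes because that class extends to $Z$.

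We have no bound for $F$, so Lemma~\ref{lem:variance} cannot be applied to it directly. The next proposition gets around this by truncating at suitable quantiles.

\begin{proposition}\label{prop:rigid}
For large $B$, every real function $F$ that satisfies \eqref{eq:global} and the homogeneous equations in \eqref{eq:local} has $\bP(F\ne0)<1/|S|$.
\end{proposition}

Granting this, choose $\zeta$ and $g$ at random. The expected number of $c\in S$ with $F(g_c,\zeta)\ne0$ is less than one. This contradicts the last equation in \eqref{eq:local} and proves Theorem~\ref{thm:II}.

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Give the part $f_I$ rank $|I|$, and the part $(f_I,\zeta)$ rank $m+|I|$. We shall choose constants $0<\epsilon_0<\dots<\epsilon_{2m-1}=1/(2|S|^2)$. For a part $\alpha$ of rank $j$, let $T(\alpha)$ be the least $T\ge0$ such that
\[ \bP(|F|>T\mid\alpha)\le\epsilon_j. \]
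Let $T^-(\alpha)$ be the maximum of $T(\beta)$ over the parts $\beta\subsetneq\alpha$, with $T^-(\emptyset)=0$. We prove by descending induction on $j$ that for a suitable constant $C_j$,
\begin{equation}\label{eq:claim}
T(\alpha)\le C_j\,T^-(\alpha)\quad\text{with probability }1-o(1),\text{ for }\alpha\text{ of rank }j.
\end{equation}
The case $j=0$ says that $T(\emptyset)=0$, which proves the proposition.

At stage $j$, the number $\epsilon_j$ is already fixed. We choose $C_j$ large and $\delta>0$ small, and require $\epsilon_{i-1}\le\delta^2\epsilon_i$ for $1\le i\le j$. These requirements are compatible for different stages. Implied constants below do not depend on these choices.

\emph{Step 1: a first bound.}
Given $(f,\zeta)$ in the cell $c$, complete $f$ to a grid $g$ by choosing the other forms at random in the classes $\tau_i$. Then
\begin{equation}\label{eq:cone}
F(f,\zeta)=-\sum_{c'\ne c}\nu_g^c(c')\,F(g_{c'},\zeta).
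\end{equation}
The marked tuple $(g_{c'},\zeta)$ has the law of $\bP$ conditioned on the cell $c'$ and on the part $\beta_{c'}=(f_I,\zeta)$, where $I=\{i:c_i=c'_i\}$. So with probability at least $1/2$, we have $|F(g_{c'},\zeta)|\le T(\beta_{c'})$ for all $c'$. Together with \eqref{eq:claim} in ranks above $j$, this gives
\[ |F(f,\zeta)|\le C\max\{T(\beta):\beta\text{ a part of rank}\le j\} \]
with probability $1-o(1)$. Here $C\ge1$ depends only on the earlier stages.

Fix a shape of rank $j$. Let $\mathcal{X}$ be the set of parts $\alpha$ of that shape for which $T(\alpha)>C_jT^-(\alpha)$, and put $\rho=\bP(\alpha\in\mathcal{X})$. Let $\beta\not\subset\alpha$ have rank at most $j$. Then $\alpha\cap\beta$ is strictly contained in both parts, and Markov's inequality gives
\[ \bP\bigl(T(\beta)>T(\alpha\cap\beta)\mid\alpha\cap\beta\bigr)\le\delta^2. \]
By Corollary~\ref{cor:rare},
\begin{equation}\label{eq:tail}
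\bP\bigl(\alpha\in\mathcal{X},\ |F|>CT(\alpha)\bigr)=O(\delta^2)\rho+o(1).
\end{equation}

\emph{Step 2: truncation.}
For a marked part $\beta$, put $t(\beta)=CT(\alpha)$ if $\beta\supset\alpha$, and $t(\beta)=T(\alpha\cap\beta)$ otherwise. We allow the mark of $\beta$ to differ from that of $\alpha$. Call $\beta$ \textbf{tame} if $\bP(|F|>t(\beta)\mid\beta)\le\delta$.

The event that $\alpha\in\mathcal{X}$ and some marked part is not tame has measure $O(\delta)\rho+o(1)$, for $\bP$ and for $\bQ_h$. For $\beta\supset\alpha$, this follows from \eqref{eq:tail}, Markov's inequality and Proposition~\ref{prop:count}. For other $\beta$, the probability of not being tame given $\alpha\cap\beta$ is at most $\epsilon_{j-1}/\delta\le\delta$, and Corollary~\ref{cor:rare} applies.

Put $\Psi=0$ if $\alpha\notin\mathcal{X}$, and otherwise
\[ \Psi(f,\zeta)=-\frac1{T(\alpha)}\sum_{c'\ne c,\ \beta_{c'}\supset\alpha}\nu^c_{g^0}(c')\;\bP\bigl[F\,1_{|F|\le CT(\alpha)}\bigm|\beta_{c'},c'\bigr]. \]
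On each cell this is a sum of at most $|S|$ functions of parts, each of size $O(C)$. Suppose that $\alpha\in\mathcal{X}$ and that all marked parts of $(f,\zeta)$ are tame. Average \eqref{eq:cone} over the grids with $|F(g_{c'},\zeta)|\le t(\beta_{c'})$ for all $c'$; these have probability $1-O(\delta)$. We obtain
\begin{equation}\label{eq:approx}
F(f,\zeta)/T(\alpha)=\Psi(f,\zeta)+O(\kappa),\qquad\kappa=\delta C+1/C_j+o(1).
\end{equation}
If $\alpha$ carries a mark other than $\zeta$, then no $\beta_{c'}$ contains $\alpha$, and the same argument gives $F(f,\zeta)/T(\alpha)=O(\kappa)$.

\emph{Step 3: the variance.}
We claim that
\[ \bP[\Psi^2]=O(\kappa^2+\delta C^2)\rho+o(1). \]
If $\alpha$ is unmarked, then \eqref{eq:global} and \eqref{eq:approx} give $\sum_ls_l\Psi(f,\zeta_l)=O(\kappa)$ whenever all marked parts are tame. The sum is always $O(C)$, so the claim follows from Lemma~\ref{lem:variance} applied to $s\Psi$. If $\alpha$ carries the mark $\zeta_1$, the same equations give $\Psi(f,\zeta_1)=O(\kappa)$ in the tame case. This bounds $\bQ_k[\Psi(f,\zeta_1)^2]$, and the claim follows from Proposition~\ref{prop:count}.

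On $\mathcal{X}$ we have $T(\alpha)>0$, so by minimality $\bP(|F|>T(\alpha)/2\mid\alpha)>\epsilon_j$. By \eqref{eq:approx} and Chebyshev's inequality,
\[ \epsilon_j\rho\le O(\kappa^2+\delta C^2)\rho+o(1). \]
For $C_j$ large and $\delta$ small this forces $\rho=o(1)$, which is \eqref{eq:claim}.
\end{proof}

\appendix

\section{Hecke characters in families}\label{app:hecke}

In both appendices we keep $P$ fixed while $B\to\infty$; a diagonal argument then lets $P$ grow. The letter $C$ denotes exponents independent of $\eta$, $k$ and $P$.

Let $\mathcal{D}_{i,a}$ be the distribution on $f_i^0+W\Lambda_i$ with weights proportional to $\omega(f/B_i)$, where $\omega\ge0$ is a smooth bump function supported within distance $1/P$ of $g^0_{i,a}$. Draw $f_1,\dots,f_d$ from such distributions, and let $x\subset Z$ be their zero scheme.

For a unitary Hecke character $\chi$ of a number field $K$, put
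\[ \widehat\mu_K(\chi)=\sum_{\mathfrak p}\mu(\Nm\mathfrak p)\,\chi(\mathfrak p), \]
the sum being over unramified primes with norm in $\mathcal{P}$. Analytic conductors include the discriminant. If the conductor is at most $B^C$, then only boundedly many primes of $\mathcal{P}$ ramify, and their total weight is $O(1/y)$.

\begin{lemma}\label{lem:hecke}
Given $C$ and $\eta$, there is a $\delta>0$ such that the following holds with probability $1-O(B^{-1/6})$. The scheme $x$ is the spectrum of a field $K$ of degree $N$. For every $\chi$ of analytic conductor at most $B^C$,
\[ \widehat\mu_K(\chi)=\begin{cases}\widehat\mu_\QQ(\chi_0)+O(y^{-\delta})&\text{if }\chi=\chi_0\circ\Nm,\\ O(y^{-\delta})&\text{if $\chi$ does not factor through the norm.}\end{cases} \]

\begin{proof}
The monodromy group of a generic linear section is the symmetric group $\mathfrak S_N$ \cite[III.1]{ACGH}. A thin set contains a proportion $O(B^{-1/2}\log B)$ of the integral points in a box of side $B$ \cite[\S13.1]{Se}. So we may assume that the normal closure $\widetilde K$ has group $\mathfrak S_N$. By the same bound, two independent choices of $x$ give the same quadratic subfield of $\widetilde K$ with probability $O(B^{-1/2}\log B)$.

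Call $\widetilde K$ \textbf{bad} if some subfield $L$ has a character $\chi$, of analytic conductor at most $B^{C'}$ and not factoring through the norm to $\QQ$, with $|\widehat\mu_L(\chi)|>y^{-\delta}$. By \cite[Theorem~1.3]{LS}, a faithful irreducible character of a finite group is a rational combination of monomial characters all of whose constituents are faithful. Apply this to the standard character of $\mathfrak S_N$ and twist by $\chi_0$. For suitable $C'$, we see that the lemma holds whenever $\widetilde K$ is not bad. By the Cauchy--Schwarz inequality, it remains to show that the bad fields have at most $B^{1/10}$ different quadratic subfields.

Take $J$ bad fields $\widetilde K_j$ with different quadratic subfields. Let $\rho_j$ be the representation of the Weil group $\mathcal{W}$ of $\QQ$ induced from the offending character. It has no constituent of dimension one, and it is abelian on the normal subgroup $\mathcal{W}_j$ belonging to $\widetilde K_j$. By Mackey's formula, $L(s,\rho_j\otimes\overline\rho_l)$ is a product of Hecke $L$-functions. It has a pole only if a constituent $\sigma$ of $\rho_j$ occurs in a twist of $\rho_l$.

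For a given $\sigma$, this happens for at most three indices $l$. Otherwise three of the quadratic subfields, say those with indices $1,2,3$, generate a field of degree $8$. As $N\ge5$, we then have
\[ \mathcal{W}=\mathcal{W}_1\mathcal{W}_2=(\mathcal{W}_1\cap\mathcal{W}_2)\,\mathcal{W}_3. \]
The first equality makes $\sigma(\mathcal{W}_1\cap\mathcal{W}_2)$ central. The second then makes $\sigma(\mathcal{W})$ abelian, a contradiction.

Let $a_j(p)$ be the trace of Frobenius in $\rho_j$, or zero if $p$ ramifies. Extend $a_j$ multiplicatively to squarefree integers, and by zero to other integers. On $\operatorname{Re}s\ge3/4$, the series $\sum a_j(n)\overline{a_l(n)}n^{-s}$ equals $L(s,\rho_j\otimes\overline\rho_l)$ times a holomorphic factor of size $B^{o(1)}$. When there is no pole, the convexity bound gives
\[ \sum_na_j(n)\overline{a_l(n)}e^{-n/Y}\ll Y^{3/4}B^{C''}. \]
In any case this sum is at most $Y^{1+o(1)}$.

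After losing a factor $O(\log y)$ in $J$, we may assume that the sums over one dyadic interval $[y',2y']$ are all $\gg y^{-\delta}/\log y$. Fix $t$ with $y^t\ge B^{8C''}$, raise these sums to the power $t$, and put $Y=y'^t$. Terms with a repeated prime are negligible if $t\delta<1$. The Bombieri--Selberg form of Bessel's inequality gives
\[ J\,Y^{2-2\delta-o(1)}\le Y\bigl(Y^{1+o(1)}+J\,Y^{3/4}B^{C''}\bigr). \]
For small $\delta$ we conclude that $J\le y^{4t\delta+o(1)}\le B^{1/10}$.
\end{proof}
\end{lemma}

\section{Resultants with small prime factors}\label{app:count}

Here we prove Proposition~\ref{prop:count}.

\subsection*{The weights}

We need collections $x_1,\dots,x_t$ of at most four linear sections, obtained by allowing two choices for at most two of $f_1,\dots,f_d$. Generically they are reduced, pairwise disjoint, and disjoint from $L_0=0$. Write $K=\prod K_l$ for their algebra of functions. Since $e=4N$, the evaluation map
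\[ \operatorname{ev}\colon\Lambda_m\otimes\QQ\to K,\qquad f_m\mapsto\alpha=\bigl((f_m/L_0^e)(x_l)\bigr)_l \]
is generically surjective. By spreading out, there is a nonzero integral polynomial $Q$ in the linear forms with the following properties when $Q\ne0$. The algebra $K$ is unramified outside $Q$, we have
\[ Q\,\mathcal{O}_K\subset\operatorname{ev}(\Lambda_m)\subset Q^{-1}\mathcal{O}_K, \]
and $R(x_l,f_m)$ equals $\Nm\alpha_l$ times a unit of $\ZZ[1/Q]$ independent of $f_m$. We take $Q$ divisible by the corresponding polynomials for subcollections.

For a single $x$ with field $K$, and a prime $\ell>P$, let $\delta_\ell(x)$ be the proportion of $f_m$ modulo $\ell$ with $\ell\nmid R(x,f_m)$. Put $\delta_\ell(x)=1$ for $\ell\le P$, and
\[ \mathfrak s(x)=\bigl(\operatorname{Res}_{s=1}\zeta_K\bigr)^{-1}\prod_\ell\delta_\ell(x)\,\zeta_{K,\ell}(1). \]
The factors with $\ell\nmid WQ$ equal $1$. Let $\varpi(x)=1/\mathfrak s(x)$ if $K$ is a field and $Q\,\mathfrak s(x)\ne0$, and let $\varpi(x)=0$ otherwise. A nonzero $\delta_\ell$ is at least $1-N/\ell$, and the residue is $O((\log B)^{N-1})$. Hence $\varpi\ll(\log B)^N$.

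Put
\[ \Omega_h(n)=\log y\sum_{p_1\cdots p_h=n}s(p_1)\cdots s(p_h), \]
the sum being over ordered tuples of distinct primes in $\mathcal{P}$. It is $O(\log y)$.

Fix a cell. Choose one or two marks at random, let $q$ be the product of their primes, and draw all forms from the $\mathcal{D}_{i,c_i}$ conditioned on the marks. Let $h$ plus the number of marks be $k$ or $k+1$, and put
\[ w(f)=\varpi(x)\,\Omega_h(R^*(f)/q),\qquad\phi=\phi_h(u-\log q/\log y). \]
An event is \textbf{negligible} if its probability is smaller than every power of $1/\log B$. By the bounds above, such events do not affect moments of $w$.

\begin{lemma}\label{lem:HL}
Outside a negligible set of marks and linear forms, either some $\varpi(x_l)$ is zero, or the mean over $f_m$ of $\prod_lw(x_l,f_m)$ equals
\[ (1+o(1))\,\phi^t\prod_{\ell\mid Q,\ \ell>P}\bigl(1+O(1/\ell)\bigr). \]
The constant in $O(1/\ell)$ depends only on $N$.

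\begin{proof}
Conditioning on the marks multiplies probabilities by at most $y^C$. For small $\eta$, we may thus assume that $Q\ne0$ and that all $K_l$ satisfy Lemma~\ref{lem:hecke}. Put $\mathfrak m=Wq^2|Q|^3\le B^C$. For large $k$, the height $B_m$ exceeds any given power of $B$.

\emph{Reduction to id\`{e}les.}
We omit from $\Omega_h$ the primes dividing $\mathfrak m$. We also count ordered factorizations of $(\alpha_l)$, away from $\mathfrak m$, into primes with norm in $\mathcal{P}$, without asking that the norms be distinct. Both changes only affect a set of $f_m$ of probability $O(1/y)$.

By Poisson summation along the kernel of $\operatorname{ev}$, the law of $\alpha$ is given, up to a negligible error, by a smooth density $\Phi_\infty$ on a coset of a lattice. Its support lies in $(K\otimes\RR)^\times$, because $R(g^0_c)\ne0$. It varies on a relative scale at least $B^{-C}$. The congruences on $f_m$, and the conditions that the $R^*(x_l,f_m)/q$ be prime to $\mathfrak m$, define a compact open set $\mathcal{U}\subset\prod_{\ell\mid\mathfrak m}(K\otimes\QQ_\ell)^\times$. It is stable under the units congruent to $1$ modulo $\mathfrak m$.

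Let $\Phi$ be the function on id\`{e}les that is the product of the id\`{e}le norm, $\Phi_\infty$, the indicator of $\mathcal{U}$, and the indicator of the units away from $\mathfrak m$. Apply Fourier inversion on the id\`{e}le class group to $z\mapsto\sum_{\alpha\in K^\times}\Phi(\alpha z)$. The mean of $\prod_l\Omega_h$ becomes
\begin{equation}\label{eq:fourier}
\prod_l\frac{\log y}{\operatorname{Res}_{s=1}\zeta_{K_l}}\cdot\int\widehat\Phi(\chi)\prod_l\widehat\mu_{K_l}(\chi_l)^h\,d\chi .
\end{equation}
Here $\chi_l$ has conductor dividing $\mathfrak m$, and $d\chi_l=d\tau/2\pi$ on each line $\chi_l|\cdot|^{i\tau}$. The local measures are $\zeta_{K,\ell}(1)\,d\alpha/|\alpha|$ with $d\alpha$ self-dual. Thus
\[ |\widehat\Phi(\chi)|\le\widehat\Phi(1)=(1+o(1))\prod_{\ell\mid\mathfrak m}\delta_\ell\,\zeta_{K,\ell}(1), \]
where $\delta_\ell$ is the probability of the coprimality condition at $\ell$. It equals $1$ for $\ell\mid Wq$, and $1-O(1/\ell)$ otherwise.

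Integration by parts removes the characters of analytic conductor greater than some $B^C$. The remaining ones have total measure at most $B^{C'}$. So for large $k$, Lemma~\ref{lem:hecke} leaves only the characters $\chi_l=(\psi|\cdot|^{i\tau})\circ\Nm$, where $\psi$ is a Dirichlet character. The conductor of $\psi$ divides $N\mathfrak m$, and we may replace $\widehat\mu_{K_l}(\chi_l)$ by
\[ D(\psi,\tau)=\sum_p\mu(p)\psi(p)p^{-i\tau}. \]

\emph{Dirichlet characters.}
Fix $j$ with $y^j\ge B^{3C}$. The hybrid large sieve \cite[Theorem~3]{Gal}, applied to $D^j$, gives
\begin{equation}\label{eq:hybrid}
\sum_\psi\int_{|\tau|\le B^C}|D(\psi,\tau)|^{2j}\,d\tau\ll1,
\end{equation}
the sum being over primitive $\psi$ of conductor at most $B^C$. We take $h\ge2j+2$. Then the pairs with $|D|\ll1/\log y$ contribute $o(1)$ to $\log y\sum\int|D|^h$.

Call $\psi\ne1$ \textbf{large} if $|D(\psi,\tau)|>1/\log y$ for some $|\tau|\le B^C$. Since $\partial D/\partial\tau\ll\log y$, the bound \eqref{eq:hybrid} leaves $O((\log y)^{2j+2})$ large characters. By Siegel's theorem and the Vinogradov--Korobov zero-free region \cite[Chapter~9]{Mo}, their conductors exceed every fixed power of $\log B$.

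Let $\mathfrak f$ be the part prime to $W$ of such a conductor. A mark divides $\mathfrak f$ with probability $O(1/y)$. If no mark does, then $\psi$ can occur only when $\mathfrak f\mid Q^3$. The zeros of a fixed nonzero polynomial modulo $\mathfrak f$ have density $O(\mathfrak f^{-c})$ for some $c>0$. So this event has probability $O(\mathfrak f^{-c}+B^{-c/4})$. Indeed, if $\mathfrak f>B^{1/2}$, we use a divisor between $B^{1/4}$ and $B^{1/2}$, or else a prime factor greater than $B^{1/4}$. Thus large characters occur only on a negligible set.

\emph{The main term.}
The same zero-free region gives $D(1,\tau)\ll1/\log y$ for $1\le|\tau|\le B^C$. For $|\tau|\le1$, the prime number theorem gives $D(1,\tau)=\widehat\phi_1(\tau\log y)$ up to any power of $1/\log y$. On the support of $\Phi$ we have $\log|z_l|/\log y=u-\log q/\log y+o(1)$. Fourier inversion in $\tau$ therefore turns \eqref{eq:fourier} into
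\[ (1+o(1))\,\phi^t\,\widehat\Phi(1)\prod_l\bigl(\operatorname{Res}_{s=1}\zeta_{K_l}\bigr)^{-1}. \]
Multiplying by $\prod\varpi(x_l)$ gives the result.
\end{proof}
\end{lemma}

\subsection*{Proof of Proposition~\ref{prop:count}}

The product in Lemma~\ref{lem:HL} tends to $1$ in $L^2$ as $P\to\infty$. Indeed, a prime $\ell$ divides $Q$ with probability $O(1/\ell)$, independently for the primes up to a small multiple of $\log B$. The larger prime factors of $Q$ contribute $1+o(1)$ in total.

Since $R$ is irreducible, the locus where $R(x,\cdot)$ vanishes identically has codimension at least two. By Ekedahl's sieve \cite{Ek}, a random integral point reduces into this locus modulo some $\ell>P$ with probability $o(1)$. The law of $x$, averaged over the marks, has bounded density with respect to the unconditioned law. Hence $\varpi(x)\ne0$ with probability $1-o(1)$.

Now take $i\ne j$. Draw second copies of $f_i$ and $f_j$, and let $f^{(1)},\dots,f^{(4)}$ be the four resulting tuples. Then
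\begin{equation}\label{eq:box}
\text{the mean of }\ \prod_{l=1}^4\bigl(w(f^{(l)})-\phi\bigr)\ \text{ is }o(1).
\end{equation}
If $i,j<m$, this follows by expanding the product and applying Lemma~\ref{lem:HL} with $t\le4$. If $j=m$, the mean over the two copies of $f_m$ is the square of a similar expression with $t\le2$.

Let $G_{i,a}$ consist of $M=\lfloor B^{1/(2m)}\rfloor$ independent samples from $\mathcal{D}_{i,a}$. General position is a condition on at most $m$ forms at a time, so it fails with probability $O(M^m/B)$. This gives 1). For small $\eta$, Chernoff's bound gives 2).

Form the analogue of \eqref{eq:box} for the samples, normalizing each residue class by its expected size. It is a nonnegative random variable, being a sum of squares. Its expectation differs from \eqref{eq:box} by $O(y^C/M)$, which accounts for repeated samples. By Markov's inequality we may choose the samples so that it is $o(1)$, for all the finitely many cells, indices and values of $h$. By 2), the normalization does not matter. Two applications of the Cauchy--Schwarz inequality now show that
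\[ (w-\phi)\,\psi\psi' \]
has mean $o(1)$ under $\bP$ or $\bP_2$, whenever $\psi$ and $\psi'$ are bounded functions of parts.

Finally, for $h=k,k+1$, let $\bQ_h$ give to $(f,\zeta_1,\dots,\zeta_h)$ the mass
\[ |S|^{-1}M^{-m}\,\varpi(x)\,s_1\cdots s_h\log y. \]
Summing over the unobserved primes produces the weight $w$. The only discrepancy comes from primes $p\in\mathcal{P}$ that exactly divide $R(f)$ but are not marks. For these, $f$ reduces modulo $p$ into a fixed locus of codimension at least two, so they occur for a proportion $O(1/y)$ of the tuples. This proves 3). \qed

\end{document}
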